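\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{facts}[theorem]{\indent\sc Facts}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Li}{\mathrm{Li}}
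\DeclareMathOperator{\ord}{ord}

\title{Polynomially many linearly independent values\\ of hypergeometric functions and $G$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
David, Hirata-Kohno and Kawashima proved the linear independence of the values of ${}_dF_{d-1}$ and its contiguous functions at $m$ algebraic points, under a hypothesis which forces each point to have height larger than $2^{dm}$. Their theorem thus provides $O(\log X)$ independent values at points of height at most $X$. We replace $\log X$ by a power of $X$, at both complex and $p$-adic places. Over a number field of degree $\delta$, the values at the points of height at most $X$ span a space of dimension $\gg X^{\delta}/(\log X)^{3/4}$. For an arbitrary non-rational $G$-function and its derivatives we obtain $\gg X^{\delta}/\log X$, which is best possible. We also give polynomial bounds for points in arithmetic progression, for arbitrary numerators with almost any denominator, and for a single polylogarithm. The proofs rest on an interpolation determinant built from many M\"obius pull-backs of one function.
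\end{abstract}

\section{Introduction}
The hypergeometric series ${}_dF_{d-1}$ with rational parameters and the polylogarithms $\Li_d(z)=\sum_{n\ge1}z^n/n^d$ are the basic examples of Siegel's $G$-functions. Their values at distinct algebraic points are expected to satisfy only those linear relations which have a geometric explanation. For the complex values of Gauss' function one has the theory of $1$-periods \cite{HW}. In higher order, the known results concern points very close to the origin.

\medskip

The general theorems of E.~Bombieri \cite{Bom} and Y.~Andr\'e \cite{And}, recently made explicit by M.~Orr \cite{Orr}, treat a fixed differential system at a point whose height is large in terms of that system. For polylogarithms, sharper criteria come from explicit Pad\'e approximations, as in the works of E.~M.~Nikishin \cite{Nik} and M.~Hata \cite{Hat}. S.~David, N.~Hirata-Kohno and M.~Kawashima extended this approach to several points \cite{DHK1,DHK2,DHK}. Their main theorem on $G$-functions \cite[Theorem~2.3]{DHK} states that $1$ and the values of $d$ contiguous functions ${}_dF_{d-1}$ at $\alpha_1/\beta,\ldots,\alpha_m/\beta$ are linearly independent over a given number field, provided that an explicit quantity $V_v(\boldsymbol\alpha,\beta)$ is positive. Kawashima \cite{Kaw} has since proved a criterion of the same kind for multiple polylogarithms.

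These criteria allow only logarithmically many values. Indeed, $V_v(\boldsymbol\alpha,\beta)>0$ implies that each $\alpha_i/\beta$ has height larger than $2^{dm}$. Among the values at points of height at most $X$, one obtains in this way at most $1+\log_2X$ independent numbers. When $F$ is irreducible of order at least $3$ and does not reduce to $1$-periods, we know of no earlier bound of larger order than $\log X$.

\medskip

Where complete independence is out of reach, or false, one asks for the dimension of the space spanned by the values. This has been studied at a fixed point, with the weight growing. We refer to S.~Fischler and T.~Rivoal \cite{FR} for $G$-functions, to Fischler \cite{Fis}, who passed from a logarithmic bound to a power by giving up explicit constructions, and to L.~Mistiaen \cite{Mis}.

In this article the function is fixed and the number of points grows. We remove the hypothesis $V_v(\boldsymbol\alpha,\beta)>0$, and show that the dimension is still at least a power of the number of points. For the set of all points of bounded height, we determine the exact order of the lower bound which is valid for every $G$-function.

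\medskip

The idea is to regard the same values as values of many different functions. Suppose that $M$ M\"obius transformations $\phi_i$ send $s$ auxiliary points $z_j$ into the given set. The functions $F\circ\phi_i$ are independent because their singularities differ, whereas all the numbers $F(\phi_i(z_j))$ lie in the space under study. We show that its dimension is at least $\min\{s,\sqrt M\}$, up to logarithmic factors. Here $M$ may be much larger than the number of given points. It is essential that the denominators of each $F\circ\phi_i$ are cleared separately, so that the cost does not depend on the total number of singularities.

Several tools are classical. Interpolation determinants are due to M.~Laurent \cite{Lau}, and to Bombieri and J.~Pila \cite{BP}. Our zero estimate is a form of Shidlovskii's lemma at several points, as in D.~Bertrand and F.~Beukers \cite{BB}. We apply it to a subspace of extremal slope, in the manner of G.~Faltings and G.~W\"ustholz \cite{FW}. M.~Nagata \cite{Nag} worked with many points simultaneously to show that $G$-functions rarely take rational values. The use of lines which are rich in a grid goes back to G.~Elekes \cite{Ele}.

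\section{Notations and main results}
Let $K$ be a number field of degree $\delta$ with ring of integers $\OK$, and let $v$ be a place of $K$. We write $\C_v$ for the completion of an algebraic closure of $K_v$ and regard $\Qb$ as a subfield of $\C_v$. The absolute value $|\cdot|$ of $\C_v$ is the one extending the ordinary or the $p$-adic absolute value of $\Q$. The absolute multiplicative Weil height is denoted by $H$.

For $P\in\OK[z]$, let $\|P\|$ be the maximum, over the complex embeddings of $K$, of the sum of the moduli of the coefficients. The product formula gives
\begin{equation}\label{liouville}
|\Delta|\ge\|\Delta\|^{-\delta}\qquad(\Delta\in\OK\setminus\{0\}).
\end{equation}
Every $\xi\in K$ can be written $u/w$, with $u\in\OK$, $w$ a positive integer, and $\|u\|,w\le H(\xi)^{\delta}$.

A series $f=\sum c_nz^n\in K[[z]]$ is a \emph{$G$-function} if it satisfies a non-zero linear differential equation over $K(z)$, and if the conjugates of $c_n$ and the least common denominator of $c_0,\ldots,c_n$ grow at most exponentially. For a subset $\Omega$ of $K$ inside the open disc of convergence of $f$ at $v$, we put
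\[
\cV_f(\Omega)=\mathrm{Span}_K\bigl(\{1\}\cup\{f^{(l)}(\xi):\ l\ge0,\ \xi\in\Omega\}\bigr)\subset K_v .
\]

Let $a_1,\ldots,a_d,b_1,\ldots,b_{d-1}$ be rational numbers, none of which is an integer $\le0$, and let
\[
F(z)={}_dF_{d-1}\biggl(\begin{matrix}a_1,\ldots,a_d\\ b_1,\ldots,b_{d-1}\end{matrix}\biggm|z\biggr)
=\sum_{n\ge0}\frac{(a_1)_n\cdots(a_d)_n}{(b_1)_n\cdots(b_{d-1})_n}\frac{z^n}{n!}.
\]
We always make the same assumption on the parameters as in \cite{DHK}:
\begin{equation}\label{param}
\text{none of the numbers $a_i$, $a_i+1-b_j$ is a positive integer.}
\end{equation}
Raising $a_i$ by $1$ amounts to applying $1+a_i^{-1}z\,\frac{d}{dz}$. Hence, if $0,1\notin\Omega$, the space $\cV_F(\Omega)$ is spanned by $1$ and the contiguous values
\[
{}_dF_{d-1}\biggl(\begin{matrix}a_1+1,\ldots,a_l+1,a_{l+1},\ldots,a_d\\ b_1,\ldots,b_{d-1}\end{matrix}\biggm|\xi\biggr)\qquad(0\le l<d,\ \xi\in\Omega).
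\]
These are exactly the numbers of \cite[Theorem~2.3]{DHK}.

In the first two theorems, $c$ and $g_0$ are positive constants depending only on $F$, $K$ and $v$. We begin with consecutive numerators.

\begin{theorem}\label{thmA}
Let $m\ge2$ and $\beta\in K^\times$. Put $g=\min_{1\le i\le m}\log|\beta/i|$ and $h=\log(mH(\beta))$. If $g\ge g_0$, then
\[
\dim_K\cV_F\Bigl(\Bigl\{\frac1\beta,\frac2\beta,\ldots,\frac m\beta\Bigr\}\Bigr)\ \ge\
c\,\min\Bigl\{\frac{mg}{h},\ \Bigl(\frac{m^2g^2}{h\log m}\Bigr)^{1/3}\Bigr\}.
\]
\end{theorem}

For arbitrary numerators we have to exclude a few denominators.

\begin{theorem}\label{thmB}
Let $h\ge1$ and $g\ge g_0$, and let $\alpha_1,\ldots,\alpha_m\in K^\times$ be distinct and of height at most $e^h$. Consider the $\beta\in K^\times$ such that $H(\beta)\le e^h$ and $|\alpha_i/\beta|\le e^{-g}$ for all $i$. With at most $c^{-1}\sqrt{mh/g}$ exceptions, they satisfy
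\[
\dim_K\cV_F\Bigl(\Bigl\{\frac{\alpha_1}\beta,\ldots,\frac{\alpha_m}\beta\Bigr\}\Bigr)\ \ge\ c\sqrt{mg/h}.
\]
\end{theorem}

Next we take all the points of bounded height in a disc. Put
\[
\Omega_R(X)=\{\xi\in K:\ 0<|\xi|<R,\ H(\xi)\le X\}.
\]

\begin{theorem}\label{thmC}
Let $f\in K[[z]]$ be a $G$-function which is not a rational function, and let $R>0$ be at most its radius of convergence at $v$. There is $c=c(f,K,v,R)>0$ such that the following hold for all $X\ge2$.
\begin{itemize}
\item[{\rm(i)}] We have $\dim_K\cV_f(\Omega_R(X))\ge cX^{\delta}/\log X$.
\item[{\rm(ii)}] If $f=F$, then $\dim_K\cV_f(\Omega_R(X))\ge cX^{\delta}/(\log X)^{3/4}$.
\item[{\rm(iii)}] If $f=\log(1-z)$, then $\dim_K\cV_f(\Omega_R(X))\le c^{-1}X^{\delta}/\log X$. Thus the order of magnitude in {\rm(i)} is best possible.
\end{itemize}
\end{theorem}

For $f=\Li_d$, the logarithms alone account for the bound (i). In this case we can dispense with the derivatives.

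\begin{theorem}\label{thmD}
Let $d\ge2$. There is $c=c(d,K,v)>0$ such that the following hold for all $X\ge2$.
\begin{itemize}
\item[{\rm(i)}] The numbers $1$ and $\Li_d(\xi)$, $\xi\in\Omega_1(X)$, span a $K$-vector space of dimension at least $c\,(X^{\delta}/\log X)^{2/3}$.
\item[{\rm(ii)}] The real numbers $1$ and $\Li_d(1/b)$, for the integers $2\le b\le X$, span a $\Q$-vector space of dimension at least $c\,X^{1/3}/(\log X)^{2/3}$.
\end{itemize}
\end{theorem}

\begin{example}
Take $K=\Q$, $v=\infty$, and integers $2\le m<\beta$. Applying Theorem~\ref{thmA} to the first $\lfloor e^{-g_0}m\rfloor$ points, we see that the values at $1/\beta,\ldots,m/\beta$ always span a space of dimension $\gg(m/\log m)^{2/3}$. For $m=\beta-1$ this is a power of $\beta$, whereas \cite[Theorem~2.3]{DHK} provides at most $1+\log_2\beta$ independent numbers. If $\beta\ge m^2$, the bound becomes
\[
\gg\min\bigl\{m,\ (m^2\log\beta/\log m)^{1/3}\bigr\}.
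\]
It reaches the order $m$ when $\log\beta\asymp m\log m$, which is the order of the threshold in \cite{DHK} for these points.
\end{example}

\begin{remark}
When $V_v(\boldsymbol\alpha,\beta)>0$, the theorem of \cite{DHK} gives the exact dimension, with numerical constants, and our results do not replace it. Beyond that range complete independence can fail. For instance, for ${}_2F_1(\frac12,\frac12;1;z)$, Pfaff's formula gives a relation between the points $\xi$ and $\xi/(\xi-1)$ whenever $1-\xi$ is a square. Still, for a general $F$ one expects a dimension of the order of the number of points, that is, $m$ in Theorem~\ref{thmA} and $X^{2\delta}$ in Theorem~\ref{thmC}~(ii). We do not prove this. To reach the dimension $\nu$, our method needs at least about $\nu$ auxiliary points and $\nu^2$ transformations when the heights are comparable. The exponents above come from counting these.
\end{remark}The plan is as follows. In Section~\ref{systems} we attach a differential system to a family of M\"obius transformations. In Section~\ref{nonvan} we construct a non-zero determinant from such a system. Section~\ref{estimates} contains the estimates and the resulting criterion, Corollary~\ref{criterion}. The four theorems are proved in Section~\ref{proofs}.

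\section{Differential systems of pull-backs}\label{systems}
\subsection{Preliminaries}
Let $y'=Ay$ be a system of rank $\mu$, with $A\in M_\mu(K(z))$. Define the matrices $A_t$ by $y^{(t)}/t!=A_ty$. For a row vector $P\in K(z)^\mu$ put $\nabla P=P'+PA$, so that $(P\cdot y)'=(\nabla P)\cdot y$ for every solution $y$.

\begin{definition}
Let $k\ge1$ be an integer and $h\ge1$. The system is \emph{$(k,h)$-admissible} if there are non-zero $q_1,\ldots,q_\mu\in\OK[z]$, with $\deg q_i\le k$ and $\|q_i\|\le e^h$, having the following properties.
\begin{itemize}
\item[(A1)] For each $T\ge1$ there is a positive integer $D_T$ such that, for $0\le t\le T$, the entries of the $i$-th row of $D_Tq_i^tA_t$ belong to $\OK[z]$, have degree at most $kt$, and have norm at most $e^{hT}$.
\item[(A2)] If the $(i,i')$ entry of $A$ is non-zero, then $q_{i'}$ divides $q_i$ in $K[z]$.
\item[(A3)] Every $\nabla$-stable subspace of $K(z)^\mu$ has the form $K(z)\otimes U$, with $U$ a subspace of $K^\mu$.
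\end{itemize}
\end{definition}

The point is that $k$ and $h$ will not grow with $\mu$. We use the following published results.

\begin{facts}\label{facts}
\begin{itemize}
\item[(i)] (Chudnovsky and Katz; see \cite[Chapters~IV and VI]{And} or \cite[Chapters~III, VII and VIII]{DGS}.) Suppose that a system has a solution whose coordinates are $G$-functions linearly independent over $K(z)$. Then its singularities are regular, and it satisfies Galochkin's condition on denominators. Together with the recurrence $(t+1)A_{t+1}=A_t'+A_tA$, this gives (A1), with all the $q_i$ equal, for some $k$ and $h$.
\item[(ii)] (Baker \cite{Bak}, Brumer \cite{Bru}.) Complex, or $p$-adic, logarithms of algebraic numbers which are linearly independent over $\Q$ are linearly independent over $\Qb$.
\item[(iii)] (Schanuel \cite{Sch}.) The field $K$ has $\asymp X^{2\delta}$ elements of height at most $X$. Using inversion and a fixed affine map, one deduces the same for the elements of any given disc of $K_v$, when $X$ is large.
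\end{itemize}
\end{facts}

We say that a M\"obius transformation has \emph{size at most $h$} if it is written as $\phi(z)=(az+b)/(a'z+b')$ with coefficients in $\OK$ of norm at most $e^h$.

\begin{lemma}\label{pullback}
Suppose that $y'=Ay$ satisfies {\rm(A1)} with all $q_i$ equal to $q_0$, where $\deg q_0\le k$. Let $\phi$ have size at most $h$, with $h\ge1$. Then the system satisfied by $y\circ\phi$ satisfies {\rm(A1)} with the same $D_T$, with the polynomial $(a'z+b')^{k+2}q_0(\phi)$, and with the parameters $(k+2,Ch)$. Here $C$ depends only on the original system.
\end{lemma}
\begin{proof}
Put $\ell=a'z+b'$ and $\epsilon=ab'-a'b$. Then $\phi(z+w)-\phi(z)=\epsilon w/(\ell(\ell+a'w))$. For $t\ge1$, the $t$-th matrix of the new system is therefore
\[
\sum_{u=1}^t\binom{t-1}{u-1}\epsilon^u(-a')^{t-u}\ell^{-t-u}A_u(\phi).
\]
The entries of $D_Tq_0^tA_u$ lie in $\OK[z]$, and have degree at most $kt$ and norm at most $e^{CT}$. Since $(k+2)t-t-u\ge kt$, multiplication by $D_T\ell^{(k+2)t}q_0(\phi)^t$ turns each term into a form of degree at most $(k+2)t$ in $az+b$ and $\ell$, with coefficients in $\OK$ of norm at most $e^{ChT}$. The lemma follows.
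\end{proof}

\subsection{General $G$-functions}\label{general}
Let $f$ be a non-rational $G$-function. Let $\cM\subset K((z))$ be the differential module spanned over $K(z)$ by $1$ and the $f^{(l)}$, $l\ge0$. Choose a submodule $\cN\supsetneq K(z)$ such that $\cS=\cN/K(z)$ is irreducible. We speak of the \emph{logarithmic case} if $\cS$ is isomorphic to $K(z)$. That case is treated directly in Section~\ref{logcase}, and we exclude it here.

Choose a basis $1,f_1,\ldots,f_\omega$ of $\cN$ made of $K[z]$-linear combinations of $1$ and the $f^{(l)}$. If $K(z)$ has a stable complement in $\cN$, this complement is unique because $\mathrm{Hom}(\cS,K(z))=0$, and we take $f_1,\ldots,f_\omega$ in it. By Facts~\ref{facts}~(i), the system satisfied by this basis has property (A1) with some polynomial $q_0$. Fix $R_0>0$ smaller than $1$, than the radius of convergence of $f$, and than $|x|$ for every non-zero root $x$ of $q_0$. Then
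\begin{equation}\label{small}
q_0(\xi)\ne0\quad\text{and}\quad f_l(\xi)\in\cV_f(\{\xi\})\qquad(\xi\in K,\ 0<|\xi|\le R_0).
\end{equation}

Let $\Sigma\subset\mathbb P^1(\Qb)$ be the set of points at which $\cS$ has no basis of solutions in formal Laurent series. It is finite and Galois stable over $K$, and it depends only on the isomorphism class of $\cS$. As the singularities are regular, $\Sigma$ is the set of points with non-trivial local monodromy. Since $\cS$ is not trivial, $\Sigma$ has at least two elements.

\begin{lemma}\label{family}
Let $\phi_1,\ldots,\phi_M$ have size at most $h$, with $h\ge1$, and suppose that the sets $\phi_i^{-1}(\Sigma)$ are distinct. Then $1$ and the $f_l\circ\phi_i$ satisfy a $(k,Ch)$-admissible system of rank $1+M\omega$, where $k$ and $C$ depend only on the chosen basis of $\cN$. These functions are linearly independent over $K$ on any disc which all the $\phi_i$ map into $|\xi|\le R_0$.
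\end{lemma}
\begin{proof}
We take the pull-backs of the system of $\cN$ by the $\phi_i$, and identify their first coordinates. To this common coordinate we attach the polynomial $1$, and to the coordinates $f_l\circ\phi_i$ the polynomial given by Lemma~\ref{pullback}. Then (A1) and (A2) hold.

The resulting differential module is an extension of $\bigoplus_i\phi_i^*\cS$ by $K(z)$. The summands are irreducible and pairwise non-isomorphic. Hence a submodule $\cW$ maps onto $\bigoplus_{i\in I}\phi_i^*\cS$ for some set $I$. If $\cW$ contains $K(z)$, it is spanned by vectors of the canonical basis. Otherwise $\cW$ is the direct sum of stable complements of $K(z)$ in the $\phi_i^*\cN$, $i\in I$. By our choice of the $f_l$, it is again spanned by vectors of the canonical basis. This proves (A3).

Finally, the linear relations over $K(z)$ among our functions form a submodule. It contains no vector of the canonical basis, so it is zero.
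\end{proof}

\subsection{Hypergeometric functions and polylogarithms}
\begin{lemma}\label{hyper}
For $f=F$, one can choose $\cN$ so that we are not in the logarithmic case and $1\in\Sigma\subset\{0,1,\infty\}$.
\end{lemma}
\begin{proof}
Let $\cM_0$ be the span of the $(z\frac d{dz})^lF$, $0\le l<d$, over $K(z)$. It is a differential module, and we claim that $\cM_0\cap K(z)=0$. Otherwise an operator of order less than $d$ in $z\frac d{dz}$, with polynomial coefficients, maps $F=\sum c_nz^n$ to a non-zero polynomial. This gives a relation $\sum_{j=0}^JQ_j(n)c_{n+j}=0$ for large $n$, with $\deg Q_j<d$ and $Q_J\ne0$. As $c_n\neq0$, we have $J\ge1$.

Write $c_{n+1}/c_n=\mathsf a(n)/\mathsf b(n)$, with $\mathsf a(n)=\prod(n+a_i)$ and $\mathsf b(n)=(n+1)\prod(n+b_j)$. We get the polynomial identity
\[
\sum_{j=0}^JQ_j(n)\prod_{0\le l<j}\mathsf a(n+l)\prod_{j\le l<J}\mathsf b(n+l)=0 .
\]
Thus $\mathsf b(n+J-1)$ divides $Q_J(n)\prod_{l<J}\mathsf a(n+l)$. By \eqref{param} it is prime to the last product. So it divides $Q_J$, although its degree is $d$. This contradiction proves the claim.

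Let $\cS$ be an irreducible submodule of $\cM_0$ and put $\cN=K(z)\oplus\cS$. Since $\cS$ contains no non-zero constant, it is not trivial. Clearly $\Sigma\subset\{0,1,\infty\}$. The elements of $\cS$ are meromorphic at $0$. If $1\notin\Sigma$, they would be single-valued and of moderate growth, hence rational, contrary to the claim.
\end{proof}

For the polylogarithm we use a smaller system. Let $\alpha_1,\ldots,\alpha_M\in K^\times$ be distinct and of height at most $e^h$, with $h\ge1$. For $\lambda\in\C_v$ put
\begin{equation}\label{polysol}
u_l=\frac{(\lambda-\log z)^l}{l!}\quad(0\le l<d),\qquad
\Phi_i=\sum_{l=0}^{d-1}u_l\,\Li_{d-l}(\alpha_iz)\quad(1\le i\le M).
\end{equation}
The sum telescopes under differentiation, and for every $\lambda$ we have
\begin{equation}\label{polysys}
u_0'=0,\qquad u_l'=-\frac{u_{l-1}}z,\qquad\Phi_i'=\frac{\alpha_i}{1-\alpha_iz}\,u_{d-1}.
\end{equation}

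\begin{lemma}\label{polylog}
The system \eqref{polysys} is $(2,Ch)$-admissible, with $C=C(d,\delta)$. For each $\lambda$, the functions \eqref{polysol} are linearly independent over $K$.
\end{lemma}
\begin{proof}
Attach the polynomial $z$ to each $u_l$, and $w_iz(1-\alpha_iz)$ to $\Phi_i$, where $w_i\le e^{\delta h}$ is a denominator of $\alpha_i$. Then (A2) holds. Every solution satisfies
\begin{align*}
u_l(z+w)&=\sum_{j=0}^lu_{l-j}(z)\frac{(-\log(1+w/z))^j}{j!},\\
\Phi_i(z+w)&=\Phi_i(z)+\int_0^w\frac{\alpha_i\,u_{d-1}(z+x)}{1-\alpha_iz-\alpha_ix}\,dx .
\end{align*}
Expanding in $w$, we obtain (A1) with $D_T=(d-1)!\,\mathrm{lcm}(1,\ldots,T)^d$.

Denote the canonical basis of the module also by $u_l$, $\Phi_i$, and let $\cW\ne0$ be a submodule. If $\cW$ contains $u_l+\eta u_{l-1}+\cdots$ with $l\ge1$, it contains the derivative $(\eta'-1/z)u_{l-1}+\cdots$. Here $\eta'-1/z\ne0$, because the derivative of a rational function has no residues. By induction $\cW$ contains $u_0,\ldots,u_l$. This settles the case where $\cW$ lies in the span of the $u_l$.

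Otherwise $\cW$ has a non-zero image in the quotient by this span. The quotient is a trivial module, so the image is spanned by constant vectors. Take $\sum\gamma_i\Phi_i+\eta u_{d-1}+\cdots$ in $\cW$, with $\gamma_i\in K$ not all zero. The coefficient of $u_{d-1}$ in its derivative is $\eta'+\sum\gamma_i\alpha_i/(1-\alpha_iz)$, which has a non-zero residue. So $\cW$ contains all the $u_l$, and (A3) follows.

In both cases $u_0\in\cW$. As the function $u_0$ is $1$, the submodule of relations is zero.
\end{proof}

\section{Non-vanishing of the interpolation determinant}\label{nonvan}
In this section and the next we fix the following data.
\begin{itemize}
\item[(D1)] A $(k,h)$-admissible system of rank $\mu$. We put $q=q_1\cdots q_\mu$.
\item[(D2)] Real numbers $g\ge2$, $1\le h'\le h$ and $\varrho>0$, and a point $z_0\in K_v$, such that $e^{-g}\varrho\ge e^{-h}$ and $|z_0|+\varrho\le e^h$.
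\item[(D3)] Distinct points $z_1,\ldots,z_s\in K$, with $s\le\mu$, such that
\[
q(z_j)\ne0,\qquad H(z_j)\le e^{h'},\qquad|z_j-z_0|\le e^{-g}\varrho .
\]
\item[(D4)] A $\C_v$-vector space $\cY$, of dimension at most $r$, of solutions $\sum_ac_a(z-z_0)^a$ with $|c_a|\varrho^a$ bounded, and elements $y_1,\ldots,y_s$ of $\cY$. The coordinates of each $y_j$ are linearly independent over $K$.
\end{itemize}
Let $\nu_j$ be the dimension over $K$ of the span of the coordinates of $y_j(z_j)$, and put $\tau=\nu_1+\cdots+\nu_s$. Our aim is a lower bound for $\tau$.

We use an integer $T$ which tends to infinity. The constants in the symbol $O$ may depend on all the data, but not on $T$. In particular they absorb the heights of the linear relations among the values, about which we know nothing. The letter $C$ denotes constants depending only on $\delta$ and $k$.

\subsection{First step: the choice of a subspace}
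Call a non-zero subspace $U\subset K^\mu$ \emph{stable} if $K(z)\otimes U$ is $\nabla$-stable. For such a subspace put
\[
\nu_j(U)=\dim_K\{u\cdot y_j(z_j):\ u\in U\},\qquad\tau(U)=\sum_j\nu_j(U).
\]

\begin{lemma}\label{decomp}
Let $U$ be stable and $1\le j\le s$. Then $\nu_j(U)\ge1$. Moreover there are $\theta_{j,l}\in\C_v$, linearly independent over $K$, and solutions $Y_{j,l}\in K[[z-z_j]]^\mu$, for $1\le l\le\nu_j(U)$, such that
\begin{equation}\label{split}
P\cdot y_j=\sum_l\theta_{j,l}\,P\cdot Y_{j,l}\qquad(P\in K[z]\otimes U).
\end{equation}
The vectors $Y_{j,l}(z_j)$ lie in $\OK^\mu$ and define independent linear forms on $U$.
\end{lemma}
\begin{proof}
Choose a basis $(\theta_{j,l})_l$ of the image of $u\mapsto u\cdot y_j(z_j)$. The coordinates in this basis are independent linear forms on $U$. Extend them to $K^\mu$, and rescale the $\theta_{j,l}$ so that they are given by vectors of $\OK^\mu$. Let $Y_{j,l}$ be the solutions with these initial values at the ordinary point $z_j$. For $P\in K[z]\otimes U$ and $t\ge0$ we have $(\nabla^tP)(z_j)\in U$. Hence both sides of \eqref{split} have the same derivatives at $z_j$. If $\nu_j(U)$ were zero, \eqref{split} would contradict (D4).
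\end{proof}

For a root $x$ of $q$ and an integer $b\ge1$, let $I(x,b)=\{i:\ord_xq_i\ge b\}$. Let $\rho_{x,b}(U)$ be the rank on $U$ of the coordinate forms indexed by $I(x,b)$. Put
\[
\rho(U)=\sum_{x,b}\rho_{x,b}(U),\qquad\kappa(U)=\frac{\tau(U)+\rho(U)}{\dim U}.
\]
The slope $\kappa(U)$ takes finitely many values. \emph{From now on, $U$ is a stable subspace of least slope}, and $\kappa=\kappa(U)$. Since $\rho(K^\mu)=\sum\deg q_i$, we have
\begin{equation}\label{slope}
0<\kappa\le\kappa(K^\mu)\le k+\tau/\mu .
\end{equation}

\subsection{Second step: a Wronskian}
For an integer $n\ge0$ put
\[
\widetilde E=\{P\in K[z]^\mu:\ \deg P_i\le n,\ q_i^T\mid P_i\ \ (1\le i\le\mu)\},\qquad
E=\widetilde E\cap(K[z]\otimes U).
\]
The divisibility conditions say that, for all $x$, $b$ and $(b-1)T\le t<bT$, the coefficient of $(z-x)^t$ in $P$ has zero coordinates on $I(x,b)$. Counting these conditions over $\Qb$, we find
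\begin{equation}\label{dimE}
\dim E\ge(n+1)\dim U-T\rho(U).
\end{equation}

\begin{lemma}\label{zero}
There is $c_0$, independent of $n$ and $T$, with the following property. If $P\in E$ is non-zero and $\ord_{z_j}(P\cdot y_j)\ge T$ for every $j$, then $n\ge\kappa T-c_0$.
\end{lemma}
\begin{proof}
We may suppose $T\ge\mu$. By (A3), the module generated by $P$ is $K(z)\otimes U'$ with $U'$ stable. Let $\mu'=\dim U'$. The vectors $P^{[a]}=(q\nabla)^aP$, $0\le a<\mu'$, form a basis of this module. As $qA$ has polynomial entries, they are polynomial vectors of degree at most $n+O(1)$. Let $W\ne0$ be their determinant in a basis of $U'$. A change of this basis multiplies $W$ by a constant, and
\[
\deg W\le\mu'(n+O(1)).
\]

Apply Lemma~\ref{decomp} to $U'$, and write $\theta'_{j,l}$ and $Y'_{j,l}$ for the objects it provides. The series $P\cdot Y'_{j,l}$ have coefficients in $K$, and the $\theta'_{j,l}$ are independent over $K$. So each $P\cdot Y'_{j,l}$ has order at least $T$ at $z_j$. Therefore
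\[
P^{[a]}\cdot Y'_{j,l}=\Bigl(q\frac d{dz}\Bigr)^a(P\cdot Y'_{j,l})
\]
has order at least $T-\mu$. Complete the $Y'_{j,l}$, by constant vectors, to a basis of the dual of $K[[z-z_j]]\otimes U'$. Computing the determinant in this basis, we get
\[
\ord_{z_j}W\ge\nu_j(U')(T-\mu).
\]

Now let $x$ be a root of $q$. By (A2), the operator $q\nabla$ preserves the conditions $q_i^T\mid P_i$. Hence the coordinates of $P^{[a]}$ indexed by $I(x,b)$ have order at least $bT$ at $x$. The sets $I(x,b)$ decrease with $b$. So the dual of $U'$ has a basis of coordinate forms of which exactly $\rho_{x,b}(U')$ are indexed by $I(x,b)$, for each $b$. This gives
\[
\ord_xW\ge T\sum_b\rho_{x,b}(U').
\]
Adding up, we obtain $\mu'(n+O(1))\ge(\tau(U')+\rho(U'))(T-\mu)\ge\mu'\kappa(T-\mu)$.
\end{proof}

\subsection{Final step}
We take $T$ large and $n=\lfloor\kappa T-c_0\rfloor-1$. The space $\widetilde E$ has the basis $q_i^Tz^a\mathbf e_i$, $0\le a\le n-T\deg q_i$, where $(\mathbf e_i)$ is the canonical basis of $K^\mu$. We regard linear forms on $\widetilde E$ as rows in this basis, and consider two kinds of rows.
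\begin{itemize}
\item[(I)] The coefficients of the polynomials $\psi(P)$, where $\psi$ runs through a fixed finite system of linear equations for $U$ with coefficients in $\OK$.
\item[(II)] For $1\le j\le s$, $0\le t<T$ and $1\le l\le\nu_j(U)$, the coefficient of $(z-z_j)^t$ in $D_Tw_j^{n+kT}\,P\cdot Y_{j,l}$. Here $w_j\le e^{\delta h'}$ is a denominator of $z_j$ with $\|w_jz_j\|\le e^{\delta h'}$.
\end{itemize}
The rows of type (II) with the same $(j,t)$ form a \emph{block}.

\begin{proposition}\label{det}
These rows contain a square matrix with determinant $\Delta\ne0$, whose rows of type {\rm(I)} span the annihilator of $E$, and which contains $S=sT-O(1)$ complete blocks.
\end{proposition}
\begin{proof}
The rows of type (I) define $E$. By \eqref{split} and Lemma~\ref{zero}, those of type (II) have no common zero in $E\setminus\{0\}$. Choose a maximal independent set of rows of type (I), and complete it to a basis by $\dim E$ rows of type (II). By \eqref{dimE} and the choice of $n$, we have $\dim E\ge T\tau(U)-O(1)$. There are exactly $T\tau(U)$ rows of type (II), so only $O(1)$ of them are omitted. Finally, none of the $sT$ blocks is empty, by Lemma~\ref{decomp}.
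\end{proof}

\section{Estimates}\label{estimates}
We keep the notation of Section~\ref{nonvan}, and put
\[
\Lambda=(\tau+\mu)(h+h'\tau/\mu).
\]
The order of $\Delta$ is $N\le\mu(n+1)$. By \eqref{slope}, we have for large $T$
\begin{equation}\label{total}
N(hT+h'n)\le C\Lambda T^2 .
\end{equation}

\begin{lemma}\label{arith}
For large $T$, the entries of $\Delta$ lie in $\OK$ and have norm at most $\exp(C(hT+h'n))$. Consequently $\log|\Delta|\ge-C\Lambda T^2$.
\end{lemma}
\begin{proof}
This is clear for the rows of type (I). In the column $q_i^Tz^a\mathbf e_i$, the entry of the row $(j,t,l)$ is $w_j^{n+kT}$ times the value at $z_j$ of
\[
\sum_{u=0}^t\frac{(q_i^Tz^a)^{(t-u)}}{(t-u)!\,q_i^u}\ \ \mathbf e_i\,(D_Tq_i^uA_u)\,Y_{j,l}(z_j).
\]
Write $q_i(z+w)=q_i(z)+w\,\widetilde q(z,w)$ and expand $q_i(z+w)^T(z+w)^a$. Each term contributing to the coefficient of $w^{t-u}$ contains at least $T-t+u\ge u$ factors $q_i(z)$. So the first factor in the sum belongs to $\OK[z]$, has degree at most $n$, and has norm at most $2^ne^{hT}$. By (A1), the whole sum is a polynomial of $\OK[z]$ of degree at most $n+kT$ and of norm $O(T2^ne^{2hT})$. As $1\le h'\le h$, the first assertion follows.

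The second assertion results from \eqref{liouville} and \eqref{total}, since $\Delta\neq0$ and $\log N!=O(T\log T)$.
\end{proof}

\begin{lemma}\label{analytic}
For large $T$ we have $\log|\Delta|\le-\dfrac{gs^2}{8r}T^2+C\Lambda T^2$.
\end{lemma}
\begin{proof}
In each of the $S$ complete blocks, replace the row $(j,t,1)$ by the combination of the rows $(j,t,l)$ with the coefficients $\theta_{j,l}$. By \eqref{split}, the new row agrees on $E$ with the form
\[
L_{j,t}(P)=\text{coefficient of $(z-z_j)^t$ in }D_Tw_j^{n+kT}\,P\cdot y_j .
\]
The difference is a combination of rows of type (I) occurring in $\Delta$. We may thus suppose that the new row is $L_{j,t}$. These operations change $\log|\Delta|$ by $O(T)$.

Let $Z_1,\ldots,Z_r$ span $\cY$, and write $y_j=\sum_b\gamma_{j,b}Z_b$. Define linear forms $c_{b,a}$ on $\widetilde E$ by
\[
P\cdot Z_b=\sum_{a\ge0}c_{b,a}(P)(z-z_0)^a .
\]
By (D2) and (D4), each basis vector $P$ of $\widetilde E$ satisfies $|c_{b,a}(P)|\le O(1)\,e^{h(n+T)}\varrho^{-a}$. We have
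\[
L_{j,t}=D_Tw_j^{n+kT}\sum_{b=1}^r\sum_{a\ge t}\gamma_{j,b}\binom at(z_j-z_0)^{a-t}\,c_{b,a}.
\]
By (D2) and (D3), and because $g\ge2$,
\[
\Bigl|\binom at(z_j-z_0)^{a-t}\Bigr|\varrho^{-a}\le2^a(e^{-g}\varrho)^{a-t}\varrho^{-a}\le e^{hT}e^{-ga/2}.
\]

Expand the determinant by multilinearity in the $S$ rows $L_{j,t}$. A term vanishes unless its $S$ pairs $(b,a)$ are distinct. In that case $\sum a\ge S^2/(2r)-S$. The sum of $e^{-g\sum a/2}$ over these terms is therefore at most
\[
\exp\Bigl(-\frac g4\Bigl(\frac{S^2}{2r}-S\Bigr)\Bigr)\Bigl(r\sum_{a\ge0}e^{-ga/4}\Bigr)^S
=\exp\Bigl(-\frac{gs^2T^2}{8r}+O(T)\Bigr).
\]
The other rows, and the factors $D_Tw_j^{n+kT}$, contribute at most $e^{C\Lambda T^2}$, by Lemma~\ref{arith} and \eqref{total}. There remains a factor $\exp(Sh(n+2T)+O(T\log T))$. It is also at most $e^{C\Lambda T^2}$, by \eqref{slope} and the inequality $S\le sT\le\mu T$.
\end{proof}

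Comparing the two lemmas, we obtain our main inequality.

\begin{proposition}\label{main}
Under {\rm(D1)--(D4)} we have
\[
gs^2\le Cr\,(\tau+\mu)(h+h'\tau/\mu),
\]
where $C$ depends only on $\delta$ and $k$.
\end{proposition}

We shall use it in the following form.

\begin{corollary}\label{criterion}
Let $\sigma\ge1$. There is $C_1=C_1(\delta,k,r,\sigma)\ge2$ with the following property. Let $\nu\ge1$ be real, and suppose that {\rm(D1)--(D4)} hold with
\begin{equation}\label{sM}
s=\lceil C_1\nu h/g\rceil,\qquad M\le\mu\le\sigma M,\qquad\text{where } M=\max\bigl\{s,\lceil C_1\nu^2h'/g\rceil\bigr\}.
\end{equation}
Then $\nu_j>\nu$ for some $j$.
\end{corollary}
\begin{proof}
Otherwise $\tau\le s\nu$, and Proposition~\ref{main} gives
\[
gs^2\le Cr\,(2s\nu h+\mu h+s^2\nu^2h'/\mu).
\]
Each of the four numbers $s\nu h$, $s^2\nu^2h'/\mu$, $sh$ and $C_1\nu^2h'h/g$ is at most $gs^2/C_1$. Moreover $\mu\le\sigma(s+C_1\nu^2h'/g)$. Hence $C_1\le Cr(3+2\sigma)$, which is false for large $C_1$.
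\end{proof}

Note that $g\le2h$ by (D2), so that $s\le2C_1\nu h/g$ in \eqref{sM}.

\section{Proof of the main theorems}\label{proofs}
In this section, $C$ and the implied constants may depend on the function, on $K$, on $v$ and on $R$. All our spaces contain $1$, so we may assume that $X$ is large.

For the systems of Lemma~\ref{family} we take $r=1$ and $\sigma=1+\omega$, and every $y_j$ is the vector formed by $1$ and the $f_l\circ\phi_i$. Suppose that all the points $\phi_i(z_j)$ belong to $\Omega$ and satisfy $0<|\phi_i(z_j)|\le R_0$. Then \eqref{small} shows that $q(z_j)\ne0$ and that $\nu_j\le\dim_K\cV_f(\Omega)$. For $f=F$ we choose $\cN$ as in Lemma~\ref{hyper}, and $g_0\ge4$ such that $e^{-g_0/2}\le R_0$.

\subsection{Proof of Theorem~\ref{thmA}}
Let $\nu$ be the dimension to be bounded. Define $s$ and $M$ by \eqref{sM}, with $(g,h,h')$ replaced by $(g/2,Ch,2\log m)$ for a sufficiently large $C$. We claim that
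\begin{equation}\label{supply}
sM\gg m^2 .
\end{equation}
As $M\ge s$, we may suppose that $s\le m/2$. Take $z_0=0$ and $z_j=j$, and consider the transformations
\[
\phi(z)=\frac{az+b}\beta,\qquad1\le a\le\frac m{2s},\quad1\le b\le\frac m2\qquad(a,b\text{ integers}).
\]
They have size at most $\delta h$, and they send each $z_j$ into $\{1/\beta,\ldots,m/\beta\}$. Put $\varrho=se^{g/2}$ if $v$ is archimedean, and $\varrho=e^{g/2}$ otherwise. In both cases $|\phi(z)|\le e^{-g/2}\le R_0$ for $|z|\le\varrho$. Since $g\le\delta h$, the inequalities in (D2) and (D3) hold.

Let us count the distinct points $\phi^{-1}(1)=(\beta-b)/a$. If $\beta\notin\Q$, they are all distinct. Suppose that $\beta=u/w$ in lowest terms. Then the pairs with $\gcd(u-bw,a)=1$ give distinct points. Among any $a$ consecutive values of $b$, at least $\varphi(a)$ have this property, where $\varphi$ is Euler's function. In either case the number of points is
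\[
\gg m\sum_{a\le m/(2s)}\frac{\varphi(a)}a\gg\frac{m^2}s .
\]
As $1\in\Sigma$ and $\Sigma$ has at most three elements, there are $\gg m^2/s$ distinct sets $\phi^{-1}(\Sigma)$. If there were as many as $M$, then Lemma~\ref{family} and Corollary~\ref{criterion} would give $\nu_j>\nu$ for some $j$, which is impossible. This proves \eqref{supply}.

If $M=s$, then \eqref{supply} gives $\nu h/g\gg m$. Otherwise $M\ll\nu^2(\log m)/g$, and \eqref{supply} gives $\nu^3h\log m\gg m^2g^2$. \qed

\subsection{Proof of Theorem~\ref{thmB}}
Put $\nu=c\sqrt{mg/h}$. We may suppose that $\nu>1$ and that there is at least one $\beta$ as in the statement, so that $g\le2\delta h$. Define $s$ and $M$ by \eqref{sM}, with $(g,h,h')$ replaced by $(g/2,Ch,h)$. For small $c$ we have $M\le m$ and $s\le c^{-1}\sqrt{mh/g}$.

Suppose that there are $s$ exceptions $\beta_1,\ldots,\beta_s$. Take
\[
\phi_i(z)=\alpha_iz\quad(i\le M),\qquad z_0=0,\qquad z_j=1/\beta_j,\qquad\varrho=e^{-g/2}/\max_i|\alpha_i| .
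\]
The sets $\phi_i^{-1}(\Sigma)$ are distinct, since $\phi_i^{-1}(\Sigma)\setminus\{0,\infty\}=\{1/\alpha_i\}$. Lemma~\ref{family} and Corollary~\ref{criterion} give $\nu_j>\nu$ for some $j$. Thus $\beta_j$ is not an exception, a contradiction. \qed

\subsection{Proof of Theorem~\ref{thmC}}
\subsubsection{The non-logarithmic case}
We prove the bound of (ii) for every $f$ in this case. By Lemma~\ref{hyper}, this includes $F$. We may assume that $R_0<R$. Fix $\xi_0\in K$ with $0<|\xi_0|<R_0/2$, and put $\varrho=|\xi_0|/2$.

\begin{lemma}\label{count}
For large $X_1$ there are $\gg X_1^{4\delta}$ transformations $\phi$, of size at most $\log X_1+C$, such that the sets $\phi^{-1}(\Sigma)$ are distinct and $0<|\phi(z)|<R_0$ for $|z|\le\varrho$.
\end{lemma}
\begin{proof}
Let $L\subset M_2(K)$ be the algebra of matrices which preserve each of the lines corresponding to the points of $\Sigma$. If $\Sigma$ has at least three elements, then $L=K$. Otherwise $\Sigma$ is a Galois stable pair, and $L$ is either $K\times K$ or a quadratic extension of $K$. Thus $M_2(K)$ is a free left $L$-module of rank $4$ or $2$. Choose a basis whose first element is a matrix $\gamma_0$ of the translation $z\mapsto z+\xi_0$. Let $\mathcal O_L$ be the maximal order of $L$, and consider the matrices $\gamma$ such that:
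\begin{itemize}
\item the coordinates of $\gamma$ lie in $\mathcal O_L$ and generate the unit ideal;
\item $\gamma/X_1$ lies in a fixed small ball around $\gamma_0$ in $M_2(K\otimes_\Q\R)$;
\item if $v$ lies above a prime $p$, the coordinates are congruent to $(1,0,\ldots,0)$ modulo a fixed large power of $p$.
\end{itemize}
These are points of a lattice of rank $4\delta$. As there are at least two coordinates, the usual sieve for coprime tuples shows that their number is $\gg X_1^{4\delta}$. They have a fixed common denominator, which gives the bound on the size. Up to a scalar they are close to $\gamma_0$ at $v$, which gives the condition on the disc.

Suppose that two of them satisfy $\gamma^{-1}(x)=\gamma'^{-1}(x)$ for every $x\in\Sigma$. Then $\gamma'\gamma^{-1}\in L$. By the first condition, it is a unit of $\mathcal O_L$. By the second, it is close to $1$ in $L\otimes_\Q\R$, so it equals $1$. Hence each set $\gamma^{-1}(\Sigma)$ arises at most $(\#\Sigma)!$ times.
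\end{proof}

Take $z_0=0$, $g=2$, $h=h'=C\log X$ and $\nu=cX^{\delta}/(\log X)^{3/4}$. In \eqref{sM} we then have $s\asymp\nu\log X$ and $M\asymp\nu^2\log X$. Lemma~\ref{count} provides $M$ transformations $\phi_i$ with $X_1\asymp M^{1/(4\delta)}$. Facts~\ref{facts}~(iii) provides $s$ points with $|z_j|\le e^{-2}\varrho$ and $H(z_j)\ll s^{1/(2\delta)}$. We have
\[
H(\phi_i(z_j))^{\delta}\ll M^{1/4}s^{1/2}\ll\nu(\log X)^{3/4}=cX^{\delta},
\]
with constants independent of $c$. For small $c$, all the points $\phi_i(z_j)$ therefore belong to $\Omega_R(X)$. Lemma~\ref{family} and Corollary~\ref{criterion} give $\dim_K\cV_f(\Omega_R(X))>\nu$.

\subsubsection{The logarithmic case}\label{logcase}
Now $\cM$ contains a non-rational element $u\in K((z))$ with $u'\in K(z)$. After subtracting an element of $K(z)$, we may write
\[
u=\sum_{i=1}^{I}\gamma_i\log(1-z/x_i),
\]
with $I\ge1$, $\gamma_i,x_i\in\Qb^\times$ and the $x_i$ distinct. If $R_0<R$ is small enough, then $u(\xi)\in\cV_f(\{\xi\})$ for all $\xi\in K$ with $0<|\xi|\le R_0$. Let $K'$ be the field generated over $K$ by the $x_i$.

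Put $B=cX^{\delta}$. There are $\gg B/\log B$ primes $\fP$ of $K'$, of degree one over $\Q$, with norm between $B$ and $2B$. For large $X$, the $x_i$ are distinct units modulo each of them. To each $\fP$ we attach a point
\[
\xi_\fP\in\Omega_R(X),\qquad|\xi_\fP|\le R_0,\qquad\xi_\fP\equiv x_1\pmod\fP .
\]
To do so, observe that every residue class modulo $\fP$ contains an element $w\in\OK$ with $\|w\|\ll B^{1/\delta}$, because the ideal $\fP\cap\OK$ has covering radius $\ll B^{1/\delta}$ in $K\otimes_\Q\R$. Take $\xi_\fP=\pi w$ with $w\equiv x_1/\pi$. Here $\pi$ is a fixed large power of $p$ if $v$ lies above $p$. If $v$ is archimedean, $1/\pi$ is a power of $2$ of size about $CB^{1/\delta}$. In both cases $H(\xi_\fP)\ll B^{1/\delta}$, so $H(\xi_\fP)\le X$ for small $c$.

By Facts~\ref{facts}~(ii), a linear relation over $K$ among the numbers $u(\xi_\fP)$ is also a relation among the columns of the matrix
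\[
\Bigl(\sum_i\gamma_i\ord_{\fP'}(1-\xi_\fP/x_i)\Bigr)_{\fP',\fP},
\]
where $\fP'$ runs through the same primes. The diagonal entries are $\gamma_1\ord_\fP(1-\xi_\fP/x_1)\ne0$. Each column has a bounded number of non-zero entries, because the $1-\xi_\fP/x_i$ have logarithmic height $\ll\log B$ and the primes have norm at least $B$. A set of columns which spans the column space must contain a non-zero entry in every row. Hence the rank is $\gg B/\log B$. This completes the proof of (i).

\subsubsection{The upper bound}
The derivatives of $\log(1-z)$ are rational functions. For $\xi\in\Omega_R(X)$, the number $1-\xi$ has height at most $2X$. It is therefore a unit outside the primes of norm at most $(2X)^{\delta}$. The group of such units has rank $\ll X^{\delta}/\log X$, and (iii) follows. \qed

\subsection{Proof of Theorem~\ref{thmD}}
We use the system of Lemma~\ref{polylog} with $|\alpha_i|\le1/2$. Take $z_0=1$, $\varrho=1/2$, $g=2$ and $h=h'=C\log X$. The solutions \eqref{polysol} are polynomials of degree less than $d$ in $\lambda$, so they span a space $\cY$ as in (D4), with $r=d$. Let $y_j$ be the solution with $\lambda=\log z_j$. Then
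\[
y_j(z_j)={}^t\bigl(1,0,\ldots,0,\Li_d(\alpha_1z_j),\ldots,\Li_d(\alpha_Mz_j)\bigr).
\]
We apply Corollary~\ref{criterion} with $\sigma=d+1$. It shows that $1$ and the $\Li_d(\alpha_iz_j)$ span a space of dimension larger than $\nu$, where $s\asymp\nu\log X$ and $M\asymp\nu^2\log X$ are given by \eqref{sM}. It remains to choose the points.

For (i), Facts~\ref{facts}~(iii) provides the $\alpha_i$ with $H(\alpha_i)^{2\delta}\ll M$, and the $z_j$ with $|z_j-1|\le e^{-2}/2$ and $H(z_j)^{2\delta}\ll s$. Then $H(\alpha_iz_j)^{2\delta}\ll\nu^3(\log X)^2$. So all the $\alpha_iz_j$ lie in $\Omega_1(X)$ when $\nu=c(X^{\delta}/\log X)^{2/3}$ and $c$ is small.

For (ii), take $z_j=15s/(15s+j)$ and $\alpha_i=1/(15si)$. Then $|z_j-1|\le1/16<e^{-2}/2$, and $\alpha_iz_j=1/b$ with
\[
b=i(15s+j)\le16sM\ll\nu^3(\log X)^2 .
\]
This is at most $X$ when $\nu=cX^{1/3}/(\log X)^{2/3}$ and $c$ is small. \qed

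\end{document}
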